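\documentclass{amsart}
\usepackage{amssymb, fullpage, enumerate, hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nm}{N}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

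\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Plectic structures in the motive of a Hilbert modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The eigenspace of a newform $f$ in the middle cohomology of a $d$-dimensional Hilbert modular variety is a tensor product of $d$ planes in two ways: analytically, through its plectic Hodge structure, and arithmetically, because its Galois representation is a tensor induction. We prove that the analytic decomposition is cut out by motivated cycles, for every non-CM form whose weights are at least $6$ (at least $4$ if $d$ is even). It is therefore defined over a number field and respected by all comparison isomorphisms. When $f$ has large Galois image, it follows that the two decompositions have the same factors, and that the Tate conjecture for motivated cycles holds for every tensor power of the eigenspace. We also obtain a plectic comparison theorem at every prime. The proof uses quaternionic and octonionic theta series on orthogonal Shimura varieties of signature $(2,6)$ and $(2,10)$.
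\end{abstract}

\maketitle

\section{Setup}

Throughout, $F$ is a totally real field of degree $d\ge 2$, with embeddings $\sigma_1,\dots,\sigma_d$ into $\Qb\subset\CC$. We fix a cuspidal Hilbert newform $f$ of weight $\mu=(\underline k+2,\underline t)$, in the conventions of \cite{LZ}, with all $k_i\ge 1$, and write $Y$ for the Hilbert modular variety of the same level. For $T\subseteq\{1,\dots,d\}$ put $n_T=\sum_{i\in T}(k_i+1)$, and put $n=n_{\{1,\dots,d\}}$. For each prime $p$ we fix an embedding $\Qb\hookrightarrow\Qb_p$. The absolute Galois group of a field $L$ is written $\Gamma_L$.

\subsection{Motives}

By a \emph{motive} we mean an object of Andr\'e's category of pure motives defined by motivated cycles \cite{And}, with coefficients in $\Qb$, and over $\CC$ unless we say otherwise. This category is semisimple and Tannakian. We use the same letter for a motive and for its Betti realisation with complex coefficients. A subspace or a linear map is \emph{motivic} if it is the realisation of a submotive or of a morphism; we often suppress Tate twists. A submotive of a motive over $\QQ$ is defined over some number field. It therefore has Betti, de Rham and \'etale realisations, and these correspond under the complex and $p$-adic comparison isomorphisms.

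If $U$ is a smooth variety with smooth projective compactification $\overline U$, the \emph{pure part} of $H^a(U)$ is the image of $H^a(\overline U)$. It is a motive, since the kernel of restriction is a sum of images of Gysin maps. Pullbacks, cup products and proper pushforwards are motivic on pure parts. For an abelian scheme $\pi:\cA\to U$ we identify $H^a(U,R^b\pi_*\CC)$ with the $2^b$-eigenspace of $[2]^*$ in $H^{a+b}(\cA)$, so its pure part is also a motive. The following lemma allows us to use algebraic coefficient systems freely.

\begin{lemma}\label{lem:coeff}
Let $\pi:\cA\to U$ and $\pi':\cA'\to U$ be abelian schemes. A morphism of variations of Hodge structure $R^b\pi_*\QQ\to R^{b'}\pi'_*\QQ(c)$ induces motivic maps on the pure parts of cohomology.
\end{lemma}

\begin{proof}
We may take $U$ connected. The morphism is a monodromy-invariant Hodge class on a fibre of $\cA\times_U\cA'$, and this class is motivated by \cite[Th\'eor\`eme 0.6.2]{And}. By the theorem of the fixed part and semisimplicity, it is the restriction of a motivated class on a compactification of $\cA\times_U\cA'$. The latter, acting as a relative correspondence, induces the given map on the graded pieces of the Leray filtration.
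\end{proof}

The variety $Y$ is a finite quotient of a union of fine moduli spaces of abelian varieties \cite[\S 2]{TX}, and its cuspidal cohomology is pure. Hence the Hecke eigenspace
\[ M=M(f)=H^d(Y,\mathcal{L}_\mu)\{f\} \]
is a motive over $\QQ$, of rank $2^d$. We twist it to have weight $n$. We write $M_B$ and $M_{\dR}$ for its Betti and de Rham realisations, which are $\Qb$-vector spaces, and $V_p$ for its $p$-adic realisation. (For $M_{\dR}$ we take the component on which the base field and the coefficient field act in the same way.)

\subsection{Plectic structures}

Let $\fH=(\CC\smallsetminus\RR)^d$, and let $\cS$ be the direct limit of the interior cohomology groups
\[ \cS_\Delta=H^d_!\Big(\Delta\backslash\fH,\ \bigotimes\nolimits_i\Sym^{k_i}\CC^2\Big) \]
over neat congruence subgroups $\Delta\subset\SL_2(F)$. Since we keep all $2^d$ components of $\fH$, complex conjugation in the $i$-th variable gives an involution $c_i$ of $\cS_\Delta$. Put $c_T=\prod_{i\in T}c_i$. By the Eichler--Shimura--Harder isomorphism \cite{Hd} we have $\cS=\bigoplus_T\cS_T$, where $\cS_\varnothing$ is the space of holomorphic cusp forms, and $\cS_T=c_T\cS_\varnothing$ has Hodge type $(n-n_T,n_T)$.

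Poincar\'e duality gives a motivic pairing $\cS_\Delta\otimes\overline{\cS_\Delta}\to\Qb(-n)$, where the bar conjugates the coefficients. We write it as a sesquilinear form $\langle\,,\rangle$, and normalise it on each component so that it is the orthogonal sum over $T$ of $(-1)^{n_T}$ times the $L^2$ inner product on $\cS_T$.

\begin{definition}
A \emph{marked motive} is a motive $N$, together with commuting involutions $c_1,\dots,c_d$ of its complex realisation and a decomposition $N=\bigoplus_TN_T$ with $N_T=c_TN_\varnothing$. Morphisms are motivic maps respecting these data. The data themselves need not be motivic.
\end{definition}

Marked motives form an abelian category. The object $\cS_\Delta$ is semisimple, since each subobject has an orthogonal complement. The motive $M$ is marked in the same way as $\cS_\Delta$. It has a basis $e_T=c_Te_\varnothing$, where $e_\varnothing$ is the class of $f$, so it is a simple marked motive. Choose a finite adelic point $g$ of $\GL_2$ such that the pullback of $f$ along $\tau\mapsto[\tau,g]$ is non-zero on the product $\fH^+$ of the upper half-planes. This pullback identifies $M$ with a direct summand of some $\cS_\Delta$.

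Let $h_i$ be the operator on $M$ which is $+1$ on $e_T$ if $i\notin T$, and $-1$ otherwise.

\begin{definition}
We let $A_i\subset\End(M)$ be the algebra generated by $h_i$ and $c_i$, and $\fa_i$ its trace-zero part.
\end{definition}

The $A_i$ are commuting algebras of $2\times2$ matrices, and $\End(M)=A_1\otimes\dots\otimes A_d$. This decomposition encodes the plectic Hodge structure of Nekov\'a\v{r} and Scholl \cite{NS}. The space $\fa_i$ has a basis $u_i^+,h_i,u_i^-$ of Hodge types $(k_i+1,-k_i-1)$, $(0,0)$ and $(-k_i-1,k_i+1)$. Here $u_i^-e_T=e_{T\cup\{i\}}$ and $u_i^+e_{T\cup\{i\}}=e_T$ for $i\notin T$, and each operator kills the remaining basis vectors.

The image of $u_i^+$ is the non-trivial step $\Fil_i^+$ of the $i$-th partial Hodge filtration. The subspaces $\Fil_i^+$ have an algebraic description through the BGG complex, which shows that they are defined in $M_{\dR}$ and that Galois conjugation permutes them as it permutes the $\sigma_i$ \cite[\S 3]{LZ}. In contrast, the definition of $A_i$ is transcendental.

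\subsection{Tensor induction}

Let $\rho$ be the $2$-dimensional $p$-adic representation of $\Gamma_F$ attached to $f$, suitably twisted. By \cite{BL} and \cite{Nek} there is an isomorphism $\psi$ from $V_p$ to the tensor induction of $\rho$. On an open subgroup of $\Gamma_\QQ$ it reads
\[ \psi:V_p\cong\rho^{\sigma_1}\otimes\dots\otimes\rho^{\sigma_d}. \]
We say that $f$ has \emph{large image} (at $p$) if this subgroup has Zariski-dense image in $\PGL_2^d$. If $f$ is not CM, then $\rho$ is irreducible on every open subgroup. By Goursat's lemma, $f$ then has large image unless two of the $\operatorname{ad}\rho^{\sigma_i}$ are isomorphic on an open subgroup, as happens for base-change forms.

Loeffler and Zerbes \cite[Conjecture 1.1]{LZ} conjecture that, for $p$ totally split and prime to the level, $\psi$ can be chosen to match the partial filtrations and partial Frobenii with those of the factors $\rho^{\sigma_i}$. Behind their conjecture lies a stronger prediction of the plectic programme: the tensor decompositions of the various realisations should all come from one decomposition of the motive. This prediction is our subject.

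\subsection{Relation to earlier work}

For $d=2$ the tensor decomposition can be recovered from Poincar\'e duality, up to the order of the factors, since $\SO_4$ is isogenous to $\SL_2\times\SL_2$. This was used by Oda \cite{Oda} on the Hodge side, and in \cite[\S 7]{LZ} on the $p$-adic side. For $d\ge3$ duality is not enough, and the results we know of treat the two sides separately.

On the Hodge side there are the factorisations of periods conjectured by Shimura and established by Harris \cite{Har} and Yoshida \cite{Yos}; see also \cite{GuM}. These are proved using $L$-values, and give no information about the Galois action. On the $p$-adic side, Jiang and Pan \cite{JP} construct an action of the plectic Galois group on localisations of completed cohomology, for one prime $p$ at a time, using partial Sen operators.

The closest result in kind is that of Ichino and Prasanna \cite{IP}. They realise the Jacquet--Langlands correspondence by a Hodge class, which is Galois-invariant if a conjecture of Kottwitz holds. We take from them the idea of moving to a larger Shimura variety on which the relevant classes become separated. The variety, and the way of reaching it, are different here.

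\section{Results: statements}

\begin{theorem}\label{thm:main}
Suppose that $f$ is not CM, and that one of the following holds:
\begin{enumerate}[(a)]
\item $k_i\ge4$ for all $i$;
\item $k_i\ge2$ for all $i$, and $f$ transfers to a totally definite quaternion algebra over $F$.
\end{enumerate}
Then each $A_i$ is a motivic subalgebra of $\End(M)$.
\end{theorem}

The transfer in (b) exists if $d$ is even, or if $f$ is square-integrable at some finite place. The theorem says that the plectic Lie algebra $\bigoplus_i\fa_i$ is a motive, and that it acts on $M$ by a morphism of motives. It is proved in \S\S\ref{sect:singular}--\ref{sect:cup}. The next lemma, which does not depend on the theorem, is needed both there and for the corollaries.

For a sufficiently large finite extension $L\subset\Qb_p$ of $\QQ_p$, and an $L$-linear representation $V$ of $\Gamma_L$, we put $\DD(V)=(V\otimes_L\mathbf{B}_{\dR})^{\Gamma_L}$. Hodge--Tate weights are the jumps of the filtration on $\DD(V)$. The comparison theorem identifies $\DD(V_p)$ with the $f$-eigenspace $D_p$ in the de Rham cohomology of $Y_L$.

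\begin{lemma}\label{lem:simple}
If $f$ is not CM, any non-zero motivic subspace of $\fa_i$ is equal to $\fa_i$.
\end{lemma}

\begin{proof}
Each $\rho^{\sigma_j}$ is irreducible on open subgroups, so the Lie algebra of the Galois image acts on $V_p$ through the sum of a semisimple algebra and the scalars. Taking determinants, we see that a subspace of $V_p$ or of $\End(V_p)$ which is stable under an open subgroup has the same mean Hodge--Tate weight as the whole space.

A motivic subspace of $\fa_i$ is a sum of Hodge components, and by the above it contains both of $u_i^\pm$ or neither. If it is proper and non-zero, it follows that $\CC h_i=\CC[u_i^+,u_i^-]$ is motivic. Each realisation of this line is then spanned by an involution, unique up to sign. The $p$-adic involution is fixed by an open subgroup, and $\DD$ takes its eigenspaces to those of $h_i$. Their mean Hodge--Tate weights differ by $k_i+1$, which is a contradiction.
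\end{proof}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:main}. Thus each $\fa_i$ is a simple motive of rank $3$.

\begin{corollary}\label{cor:descent}
The group $\Gamma_\QQ$ permutes the $A_i$ as it permutes the $\sigma_i$. Hence $A_1$ descends to a motive over $F$, and $\End(M)$ is its tensor induction to $\QQ$. In particular the plectic Galois group acts canonically on $\End(V_p)$, for every $p$.
\end{corollary}

\begin{proof}
Let $\gamma\in\Gamma_\QQ$; the theorem also applies to the conjugate form $f^\gamma$. Conjugating only the coefficients takes $\fa_i(f)$ to a simple submotive of $\End M(f^\gamma)$ containing $c_i$, which must be $\fa_i(f^\gamma)$.

Now conjugate the base field and the coefficients together, and let $A_i'$ be the conjugate of $A_j(f)$, where $\sigma_i=\gamma\sigma_j$. It remains to show that $A_i'=A_i(f^\gamma)$. The $A_i'$ define a tensor decomposition of the Hodge structure $M(f^\gamma)$, and $\Fil^1A_i'$ has image $\Fil_i^+$. Splitting each factor by Hodge type gives a basis $(e_T')$. Both $e_T'$ and $e_T$ span the Hodge component of $\bigcap_{i\notin T}\Fil_i^+$ of largest antiholomorphic degree, so they are proportional. Hence $h_i\in A_i'$, and we conclude by simplicity.
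\end{proof}

\begin{corollary}\label{cor:tate}
Suppose that $f$ has large image. Then the motivic Galois group of $\End(M)$ is $\prod_i\Aut(A_i)\cong\PGL_2^d$. It coincides with the identity component of the $p$-adic monodromy group, which therefore contains the Mumford--Tate group. For all $a\ge0$ and all $b$, every class in $V_p^{\otimes a}(b)$ fixed by an open subgroup of $\Gamma_\QQ$ is a linear combination of motivated classes.
\end{corollary}

\begin{proof}
The connected monodromy group has dimension $3d$. It lies in the motivic Galois group, which lies in $\prod_i\Aut(A_i)$ by the theorem. So all three groups are equal. A non-zero Tate class can exist only if $a$ is even and $2b=an$. As $\bar f$ is a twist of $f$, duality gives $M^\vee\cong M(n)$ over $\Qb$. Hence $M^{\otimes a}(b)\cong\End(M)^{\otimes a/2}$, and the last assertion follows from the first.
\end{proof}

For example, $M^{\otimes4}$ carries $2^d$ independent Tate classes, and Poincar\'e duality accounts for only three of them.

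\begin{corollary}\label{cor:periods}
There are bases of $M_B$ and $M_{\dR}$ over $\Qb$, adapted to the $c_i$ and to the $\Fil_i^+$ respectively, in which the full period matrix of $M$ is a Kronecker product of $d$ matrices of size $2\times2$.
\end{corollary}

\begin{proof}
The realisations of the $A_i$ decompose both spaces as tensor products of planes. The comparison isomorphism respects each $A_i$, so it is a pure tensor by the Skolem--Noether theorem.
\end{proof}

In the last corollary $p$ is arbitrary: it may be non-split, ramified, or a divisor of the level.

\begin{corollary}\label{cor:comparison}\
\begin{enumerate}[(i)]
\item The comparison isomorphism takes the $p$-adic realisation $A_{i,p}$ of $A_i$ to its de Rham realisation, and $\Fil_i^+D_p=\Fil^1\DD(A_{i,p})\cdot D_p$.
\item Suppose that $f$ has large image. There is an automorphism $\delta$ of $F$, preserving $\underline k$, such that $\psi$ takes $A_{i,p}$ to $\End(\rho^{\sigma_i\delta})$, and the $i$-th partial filtration to the filtration coming from $\DD(\rho^{\sigma_i\delta})$. In particular, $\psi$ respects the partial filtrations if no non-trivial automorphism of $F$ preserves $\underline k$.
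\item Suppose also that $p$ is totally split and prime to the level, and that the Frobenius of $D_p$ has $2^d$ distinct eigenvalues. Then $\delta=1$, and \cite[Conjecture 1.1]{LZ} holds for $f$ and $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) holds because $A_i$ is motivic and $\Fil^1A_i=\CC u_i^+$. For (ii), the $p$-adic realisations of the $\fa_i$ are the simple ideals of the Lie algebra of the monodromy group, and so are the $\mathfrak{sl}(\rho^{\sigma_j})$. The permutation of the embeddings which matches them commutes with $\Gamma_\QQ$, by Corollary \ref{cor:descent}, so it is induced by an automorphism of $F$. Comparing Hodge--Tate weights shows that it preserves $\underline k$.

For (iii) we argue as in \cite[\S 7]{LZ}. By the partial Eichler--Shimura relations \cite{Nek}, the simultaneous eigenspaces of the partial Frobenii $\varphi_i$ are the eigenlines of their product. So $\psi$ takes $\varphi_i$ to the Frobenius of the factor $\rho^{\sigma_i}$. If $\delta\ne1$, then $\Fil_i^+$ comes from another factor, and so meets both eigenspaces of $\varphi_i$. Since $k_i\ge2$, one eigenvalue has strictly small slope, and \cite[Theorem 2.2]{LZ} says that its eigenspace meets $\Fil_i^+$ trivially. Hence $\delta=1$.
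\end{proof}

\begin{remark}
We do not prove that our motivated cycles are algebraic; that would follow from the standard conjecture of Lefschetz type. Nor do we identify $\fa_1$, as a motive, with the adjoint of the rank two motive of \cite{BR}. The method does not reach forms having a weight $k_i+2$ equal to $2$ or $3$.
\end{remark}

\section{An auxiliary Shimura variety}

In case (a) of the theorem, put $r=5$ and let $C$ be the totally definite octonion algebra over $F$. In case (b), put $r=3$ and let $C$ be a totally definite quaternion algebra to which $f$ transfers. In both cases $\dim C=2r-2$, and the integers $m_i=k_i+1-r$ are non-negative. A subscript $i$ on an $F$-vector space denotes $\otimes_{F,\sigma_i}\CC$, and $\ee(t)=\exp(2\pi\sqrt{-1}\sum_it_i)$ for $t\in F\otimes\CC$.

\subsection{The variety and its cohomology}

Let $J$ be the space of Hermitian matrices $Z=\left(\begin{smallmatrix}\tau&z\\z^*&\tau'\end{smallmatrix}\right)$ over $C$, with the quadratic form $q(Z)=\tau\tau'-\Nm(z)$. Let $W$ be the sum of $J$ and a hyperbolic plane; it has signature $(2,2r)$ at every real place. Put $G=\Spin(W)$. Let $\cD_i$ be the space of oriented positive planes in $W\otimes_{\sigma_i}\RR$, which is also the tube $\{Z\in J_i:q(\operatorname{Im}Z)>0\}$. It has two components, exchanged by the conjugation $c_i$. We put $\cD=\prod_i\cD_i$ and $X=\Gamma\backslash\cD$, for a neat congruence subgroup $\Gamma\subset G(F)$.

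For $x=(x',x'')\in C^2$, define a linear form on $J$ by
\[ \nu_x(Z)=\tau\Nm(x')+\operatorname{tr}\big((x')^*(zx'')\big)+\tau'\Nm(x''). \]
Since the norm is multiplicative, $\nu_x$ is a null vector of $J^\vee$. Regarding $Z$ as the quadratic form $x\mapsto\nu_x(Z)$ embeds $\cD$ in a product of Siegel spaces. This embedding is equivariant for a homomorphism $G\to\Sp(C^2\oplus(C^2)^\vee)$, which is a half-spin representation if $r=5$, and twice a half-spin representation if $r=3$; see \cite{Sat}, \cite{Kri} and \cite{EK}. The stabiliser of the cusp at infinity is the semidirect product of the translations $J$ with a Levi subgroup $\mathbf{G}_m\cdot\Spin(J)$.

Let $\cA\to X$ be the $(\max_i m_i)$-th fibre power of the resulting abelian scheme. It is uniformised by coordinates $(Z,\zeta)$, where each factor contributes a linear form $\zeta$ on $C^2\otimes_\QQ\CC$. The involution $c_i$ lifts to $\cA$ by conjugating all coordinates at $i$.

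Choose a half-spin summand $S_i$, defined over $\Qb$, in the $i$-part of $H^1$ of one factor. Its Hodge subbundle consists of the forms $d\zeta(x)$, for $x$ in a half-spin representation $\Sigma_i\subseteq C_i^2$ of $\Spin(J)$. Let $E_i\subseteq\Sym^{m_i}S_i$ be the Cartan power, that is, the irreducible summand of highest weight. Then $E=\bigotimes_iE_i$ is a summand of the relative cohomology of $\cA$ in degree $\sum m_i$, and
\[ H_\Gamma=H^{rd}(X,E)\subseteq H^n(\cA). \]

\begin{proposition}\label{prop:pure}
The space $H_\Gamma$ is pure, and hence is a motive. Every class in it has a unique square-integrable harmonic representative.
\end{proposition}

\begin{proof}
The Baily--Borel compactification of $X$ has dimension $2rd$, and its boundary has dimension $d$. A general linear section of codimension $d+1$ is a smooth projective subvariety of $X$, of dimension greater than $rd$. By the Lefschetz theorem for quasi-projective varieties \cite[II.5.1]{GM}, $H_\Gamma$ injects into its cohomology, which gives purity.

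As $rd$ is less than the codimension of the boundary, $H_\Gamma$ equals the intersection cohomology of the compactification in this degree. That is $L^2$-cohomology, by \cite{Loo} and \cite{SS}.
\end{proof}

We put $H=\varinjlim H_\Gamma$. It is a semisimple representation of $G(F)$, which acts by motivic maps commuting with the $c_i$.

\subsection{Spinorial forms}

We view $\bigwedge^rJ_i^\vee$ as the space of constant holomorphic $r$-forms on $\cD_i$. It is the sum of two irreducible representations $\bigwedge_+$ and $\bigwedge_-$ of $\Spin(J)$, the eigenspaces of the Hodge star. We label them so that $\bigwedge_+$ is the Cartan square of $\Sigma_i$. The top Hodge piece $\Fil^{m_i}E_i$ is the $m_i$-th Cartan power of $\Sigma_i$. Let
\[ K_i^+\subseteq\textstyle\bigwedge_+\otimes\Fil^{m_i}E_i \]
be the Cartan product, so that $K_i^+\subseteq\Sym^{m_i+2}\Sigma_i$. Put $K_i^-=\bigwedge_-$ if $m_i=0$, and $K_i^-=0$ otherwise. For a vector of signs $\epsilon$ put $K^\epsilon=\bigotimes_iK_i^{\epsilon_i}$, and write $K^+$ when all the signs are positive. These spaces define $G(F\otimes\RR)$-invariant subbundles of the bundle of $E$-valued forms.

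In the usual coordinates, the highest weight of $K_i^+$ has coordinate sum $r+m_ir/2$. This sum is at most $r/2$ for a weight of a half-spin representation, and is less than $r$ for a weight of $\bigwedge^sJ_i$ when $s\ne r$. Therefore:
\begin{equation}\label{eq:weights}
\text{for $s\ne r$, $K_i^+$ does not occur in the product of $\textstyle\bigwedge^sJ_i$ with $m_i$ half-spin representations.}
\end{equation}

An $E$-valued form on $X$ defines a form on $\cA$ by means of the flat coordinates $\zeta=Za+b$: one reads $x\in\Sigma_i$ as $d\zeta(x)-dZ(x,a)$. For elements of $K^\epsilon$ the terms involving $dZ(x,a)$ vanish, by \eqref{eq:weights}. So $K^\epsilon$ is a space of constant holomorphic $n$-forms in the coordinates $(Z,\zeta)$.

Write $\zeta'$ and $\zeta''$ for the restrictions of $\zeta$ to the two copies of $C$. Let $\chi$ be the cocharacter of $\Spin(J)$ acting by $(x',x'')\mapsto(tx',t^{-1}x'')$.

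\begin{lemma}\label{lem:null}
Let $0\ne\kappa\in K_i^\pm$ and $\nu\in J_i^\vee$. If $d\nu\wedge\kappa=0$, then $\nu$ is null. Moreover $d\tau\wedge\kappa=0$ if and only if $\kappa$ has weight $m_i+2$ for $\chi$, and in that case $\kappa$ is the product of $d\tau$ with a $k_i$-form in $dz$ and $d\zeta'$.
\end{lemma}

\begin{proof}
The Hodge star turns $d\nu\wedge\kappa=0$ into $\iota_\nu\kappa=0$, where $\iota_\nu$ is contraction with respect to $q$. The anticommutator of these two operators is $(\nu,\nu)$, so $\nu$ is null. For $\nu=\tau$, the two equations say that the differential-form part of $\kappa$ lies in $d\tau\wedge\bigwedge^{r-1}\langle dz\rangle$, which is the subspace of weight $2$. For $K_i^+$, this means that the first two slots of the symmetric tensor $\kappa$ have weight $1$, and hence that all its slots do. The converse is clear.
\end{proof}

\begin{definition}
A \emph{spinorial form} of type $\epsilon$ is a closed holomorphic form on $\cD$, with values in $K^\epsilon$, which is invariant under some $\Gamma$.
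\end{definition}

The group $G(F)$ acts on these forms. On each component of $\cD$ a spinorial form has an expansion $\sum_{\nu\in J^\vee}a(\nu)\ee(\nu(Z))$, supported on the closed dual cone of that component by Koecher's principle.

\begin{lemma}\label{lem:fourier}
The coefficient $a(\nu)$ vanishes unless $\nu$ is null and non-zero.
\end{lemma}

\begin{proof}
Closedness gives $d\nu_i\wedge a(\nu)=0$ for every $i$, so Lemma \ref{lem:null} applies. The coefficient $a(0)$ is fixed by a Zariski-dense subgroup of $\prod_i\Spin(J_i)$, and $K^\epsilon$ has no invariants.
\end{proof}

\section{Proof of Theorem \ref{thm:main}, I: singular classes}\label{sect:singular}

We first show that the spinorial forms and their partial conjugates span a motive, and that this motive is controlled by its boundary values.

\subsection{The singular part of \texorpdfstring{$H$}{H}}

Any invariant form on $\cD$ has a Fourier expansion with respect to real translations, indexed by $J^\vee$. We call a class $a\in H$ \emph{singular} if, for every $g\in G(F)$, the harmonic representative of $g^*a$ has its expansion supported on null vectors (including $0$).

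\begin{lemma}\label{lem:singmot}
The singular classes form a motivic subspace, which contains the classes of spinorial forms.
\end{lemma}

\begin{proof}
If $\nu$ is not null, then some coset of a lattice in $J^\vee$ contains $\nu$ and contains no null vectors. The operator which extracts the terms indexed by this coset is a finite $\Qb$-linear combination of rational translations. A class is singular exactly when all its translates are killed by all such operators. This condition is motivic, and it can be checked on any representative. Now apply Lemma \ref{lem:fourier}.
\end{proof}

Let $H'$ be the span of the classes $g^*a-a$, with $a$ singular and $g\in G(F)$. It is motivic, and the space of singular classes is $H^{G(F)}\oplus H'$.

\begin{proposition}\label{prop:type}
We have $H'=\bigoplus_Tc_TH'_\varnothing$, where $H'_\varnothing$ is spanned by harmonic spinorial forms. Thus $H'$ is a direct limit of marked motives.
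\end{proposition}

\begin{proof}
The coefficient functions $\Phi$ of a square-integrable harmonic form generate a finite sum of irreducible unitary cohomological representations $\Pi=\bigotimes\Pi_i$ of $G(F\otimes\RR)$ \cite{BW}. For a class in $H'$ no $\Pi$ is trivial. Hence no $\Pi_i$ is trivial, as $\Gamma$ is an irreducible lattice.

We first pass from the Fourier expansion to the annihilator of $\Pi_i$, in the manner of Howe's theory of rank \cite{How}. Let $\square$ be the wave operator in the enveloping algebra of the translations at $i$. For each $\gamma\in G(F)$, left differentiation by $\square$ kills $g\mapsto\Phi(\gamma g)$. Thus the right derivative of $\Phi$ by $\operatorname{Ad}(g^{-1}\gamma)\square$ vanishes at $g$. By density of $G(F)$, every conjugate of $\square$ kills $\Phi$, and hence kills $\Pi_i$.

Take an orthonormal basis of $W_i$ whose first two vectors span the base point, and let $X_{ab}$ be the standard generators of the Lie algebra. The conjugates of $\square$ span the trace-free part of the tensor $\sum_c(X_{ac}X_{bc}+X_{bc}X_{ac})$. Write the Casimir element $\sum_{a<b}X_{ab}^2$ as $\Omega_2+\Omega_{2r}+\Omega_{\mathfrak p}$, according to the decomposition $\mathfrak{so}_2\oplus\mathfrak{so}_{2r}\oplus\mathfrak p$. Comparing the mean diagonal entries of the tensor in the two blocks gives
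\begin{equation}\label{eq:casimir}
\tfrac12(2\Omega_2+\Omega_{\mathfrak p})=\tfrac1{2r}(2\Omega_{2r}+\Omega_{\mathfrak p})\qquad\text{on }\Pi_i.
\end{equation}

By Vogan--Zuckerman \cite[\S 5]{VZ}, $\Pi_i$ is a module $A_{\mathfrak q}(\lambda)$. Here $\mathfrak q=\mathfrak l\oplus\mathfrak u$ is defined by an element $\xi=(\xi_0;\xi_1,\dots,\xi_r)$ of a compact Cartan subalgebra, and $\lambda$ is an extremal weight of $E_i^\vee$ which is a character of $\mathfrak l$. The cohomology of $\Pi_i$ begins in degree $R=\dim(\mathfrak u\cap\mathfrak p)$. In that degree it is carried by the minimal $K$-type, whose highest weight is $\lambda$ plus the sum of the roots in $\mathfrak u\cap\mathfrak p$. The non-compact roots take the values $\pm\xi_0\pm\xi_l$, so $R\le r$ occurs only in the following two cases.
\begin{itemize}
\item We have $\xi_0=0$, and exactly $s$ of the $\xi_l$ are non-zero, with $0<R=2s\le r$. Then $\lambda$, whose coordinates are all $\pm m_i/2$, must vanish. So the Casimir element acts as zero, while on the minimal $K$-type $\Omega_2=0$ and $\Omega_{2r}\ne0$. This contradicts \eqref{eq:casimir}.
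\item We have $|\xi_l|=|\xi_0|\ne0$ for all $l$. Then $R=r$, the space $\mathfrak u\cap\mathfrak p$ is holomorphic or antiholomorphic, and $\lambda$ is a multiple of $\xi$. The harmonic forms of degree $r$ take values in $K_i^\pm$ or in its transform under $c_i$.
\end{itemize}
So every place contributes degree at least $r$. As the total degree is $rd$, every place is in the second case. Finally, square-integrable harmonic forms are closed, and a closed form with values in $K^\epsilon$ is holomorphic.
\end{proof}

\subsection{Boundary values}

Let $U\subset G$ be the group of translations in $\tau'$. It is the centre of the unipotent radical of the stabiliser of an isotropic plane. We recall the structure of $\cA$ along the corresponding boundary component, from Pink's theory \cite[Chapters 4, 6 and 9]{Pin}. (For holomorphic forms, the map defined below is the Siegel operator; compare \cite{Ma}.)

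The boundary group is $\SL_2\ltimes N$. Here $N$ is a central extension of a sum of copies of the standard representation of $\SL_2$ by the group of translations in $(\tau',\zeta'')$, on which $\SL_2$ acts trivially. Dividing the space of pairs $(Z,\zeta)$ by a small congruence subgroup $\Delta\ltimes\Gamma_N$ gives a covering $\cT^+$ of $\cA$. It is open in, and homotopy equivalent to, an algebraic torus torsor $\cT\to\cB$. The base $\cB$ has coordinates $(\tau,z,\zeta')$, and is isogenous to a power of the universal abelian scheme over $\Delta\backslash\fH$.

Pullback to $\cT^+$ defines a map $\partial:H_\Gamma\to H^n(\cT)$, and \emph{this map is motivic}. Indeed, let $\overline\cA$ be a smooth projective toroidal compactification. Letting $\operatorname{Im}\tau'$ tend to infinity along a rational ray gives a homotopy from $\cT^+\to\overline\cA$ to the restriction of an algebraic map $\cT\to\overline\cA$, namely the projection to a boundary stratum. By Proposition \ref{prop:pure} every class in $H_\Gamma$ extends to $\overline\cA$, and $\partial$ is the pullback of any extension along this algebraic map.

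Let $\Lambda$ be the space of constant holomorphic forms in $dz$ and $d\zeta'$ of multidegree $\underline k$. It is defined over $\Qb$, and is the multiplicity space of $\bigotimes\Sym^{k_i}\CC^2$ in the relative cohomology of $\cB$ in degree $\sum k_i$. Hence $\cS_\Delta\otimes\Lambda$ is a submotive of the pure part of $H^n(\cB)$.

\begin{lemma}\label{lem:inj}
The pullback $\cS_\Delta\otimes\Lambda\to H^n(\cT)$ is injective.
\end{lemma}

\begin{proof}
On each component, $H^*(\cT)$ is the hypercohomology of $\Delta$ with coefficients in the Lie algebra complex $\bigwedge^\bullet(\operatorname{Lie}N)^\vee$. The representation $\bigotimes\Sym^{k_i}\CC^2$ does not occur in this complex in degrees below $\sum k_i$. So any subrepresentation of this type consisting of cocycles of degree $\sum k_i$ is a direct summand of the complex.
\end{proof}

\begin{proposition}\label{prop:boundary}\
\begin{enumerate}[(i)]
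\item Let $\alpha$ be a spinorial form. Its average over $U$ is $\sum_{t\in F^\times}a(t\tau)\ee(t\tau)$, which does not involve $d\tau'$. This average is a $\Lambda$-valued Hilbert cusp form, and its class in $\cS_\varnothing\otimes\Lambda$ is $\partial[\alpha]$.
\item The map $\partial:H'\to\cS\otimes\Lambda$ is a morphism of marked motives, and the maps $\partial\circ g^*$, for $g\in G(F)$, are jointly injective on $H'$.
\item Let $\Lambda^+$ be the space of $\kappa\in\Lambda$ with $d\tau_1\wedge\dots\wedge d\tau_d\wedge\kappa\in K^+$. If $a\in H'_\varnothing$ and $\partial(g^*a)\in\cS\otimes\Lambda^+$ for all $g$, then $a$ is spinorial of type $+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Averaging keeps the indices $\nu$ which vanish on $U$. Since $C$ is anisotropic, the null vectors among these are the multiples of $\tau$. Lemmas \ref{lem:null} and \ref{lem:fourier} show that the average has the stated shape and is pulled back from $\cB$. It is cuspidal, since the same argument applies to its translates by $\SL_2(F)$. Averaging over a compact torus does not change a cohomology class, which proves (i).

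The map $\partial$ commutes with the $c_i$, so the first part of (ii) follows from (i), Proposition \ref{prop:type} and Lemma \ref{lem:inj}. It then suffices to check injectivity on $H'_\varnothing$. The group $\Spin(J)(F)$ is transitive on rational null lines and preserves each $K^\epsilon$. So the boundary values of the translates of a form determine all its Fourier coefficients, together with their types. This gives the rest of (ii), and (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}, II: theta series}

We now construct spinorial forms having $f$ among their boundary values. The use of singular theta series to produce holomorphic differential forms goes back to Freitag \cite{Fre}.

Let $\varphi$ be a Schwartz--Bruhat function on the finite adelic points of $C^2$, and let $P_i:\Sym^{m_i+2}(C_i^2)\to K_i^+$ be maps equivariant for $\Spin(J)$. On the component of $\cD$ where $\operatorname{Im}Z$ is totally positive, put
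\[ \vartheta=\sum_{x\in C^2}\varphi(x)\,\ee(\nu_x(Z))\,\bigotimes\nolimits_iP_i(x^{m_i+2}). \]
We extend $\vartheta$ by zero to the other components.

\begin{proposition}\label{prop:theta}
The form $\vartheta$ is spinorial of type $+$.
\end{proposition}

\begin{proof}
To show that each term is closed, we need $d\nu_x\wedge P_i(x^{m_i+2})=0$. By equivariance we may assume that the null vector $\nu_x$ is a multiple of $\tau$. Then $x''=0$, so $x^{m_i+2}$ has weight $m_i+2$ for $\chi$, and Lemma \ref{lem:null} applies.

For invariance, consider the Riemann theta function $\theta(Z,\zeta)=\sum_x\varphi(x)\ee(\nu_x(Z)+\zeta(x))$. Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be the symplectic matrix of an element of a small congruence subgroup of $G(F)$, and put $j=cZ+d$. The classical transformation law is
\[ \theta(gZ,{}^tj^{-1}\zeta)=\pm\det(j)^{1/2}\,\ee(Q(\zeta))\,\theta(Z,\zeta), \]
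where $Q$ is the quadratic form attached to $j^{-1}c$. Since $g$ comes from $G$, the matrix $j$ lies in the complexified Levi subgroup, and $j^{-1}c$ lies in the opposite unipotent radical of $G$. So each $Q_i$ belongs to a copy of $J_i$ in $\Sym^2(C_i^2)$, and by \eqref{eq:weights} the map $P_i$ kills its multiples.

Take the Taylor coefficient of multidegree $(m_i+2)_i$ in $\zeta$, and apply $\bigotimes P_i$. We obtain $\vartheta(gZ)=\pm\det(j)^{1/2}\,j\cdot\vartheta(Z)$. Up to the sign, this is the automorphy factor of $K^+$. Indeed the two agree on $\Spin(J)$, and a scalar $t$ at the place $i$ acts here by $t^{2r-2}\cdot t^{m_i+2}=t^{2r+m_i}$, as required for $r$ factors $dZ$ and $m_i$ factors $d\zeta$. The sign is therefore a character of order at most two. Its kernel contains a congruence subgroup, by the congruence subgroup property for $G$ \cite{Kne}.
\end{proof}

The average of $\vartheta$ over $U$ is the sum of the terms with $x''=0$. Its components are the Hilbert theta series
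\begin{equation}\label{eq:theta}
\sum_{x'\in C}\varphi(x',0)\,P(x')\,\ee(\Nm(x')\tau),
\end{equation}
where $P$ is harmonic of multidegree $(m_i+2)_i$. Their weight at $i$ is $(m_i+2)+(r-1)=k_i+2$. The polynomials which occur span all harmonic polynomials of this multidegree. For $r=5$, this is because $\Spin(C)$ acts on the variable $x'$ through the whole of $\SO(C)$. For $r=3$, varying the projection $C_i^2\to\Sigma_i$ gives all the matrix coefficients of $\Sym^{m_i+2}$ on $C_i\cong M_2(\CC)$.

\begin{lemma}\label{lem:span}
The restriction of $e_\varnothing$ to $\fH^+$ is a linear combination of the series \eqref{eq:theta}.
\end{lemma}

\begin{proof}
For $r=3$ this is Shimizu's realisation of the Jacquet--Langlands correspondence by theta series \cite{Shi}.

For $r=5$ we show that the series span all cusp forms of this weight. Their orthogonal complement is stable under the finite adelic points of $\SL_2$. So it suffices to show that every holomorphic cuspidal representation of $\SL_2$ of this weight has non-zero theta lift to $\mathrm{O}(C)$. Since $\dim C=8>6$, we are in the convergent range of the Rallis inner product formula \cite[\S 2]{Li}. This expresses the norm of the lift as an absolutely convergent product of integrals, each pairing a local matrix coefficient with one of the Weil representation. At a real place, the discrete series of weight $k_i+2\ge4$ is a summand of the Weil representation, so the integral is non-zero for suitable data by Schur orthogonality. At a finite place $C$ is split, and the Weil representation has a model in which $\SL_2$ acts linearly on $2\times4$ matrices. It therefore has non-negative matrix coefficients with arbitrarily small support, and again the integral can be made non-zero.
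\end{proof}

\begin{proposition}\label{prop:embed}
There is an embedding of marked motives $\phi:M\to H'$ such that $\phi(e_\varnothing)$ is spinorial of type $+$.
\end{proposition}

\begin{proof}
Let $H^+\subseteq H'$ be the subobject of classes $a$ with $\partial(g^*a)\in\cS\otimes\Lambda^+$ for all $g$. At each finite level it embeds in a finite sum of copies of some $\cS_\Delta$, by Proposition \ref{prop:boundary}(ii). So it is semisimple.

By Lemma \ref{lem:singmot} we can write $[\vartheta]=a_0+a'$, with $a_0$ invariant under $G(F)$ and $a'\in H'$. Then $\partial a_0=\partial[\vartheta]-\partial a'$ is an $\SL_2(F)$-invariant element of $\cS\otimes\Lambda$, and so is zero. Hence $a'$ lies in $H^+$ and has the same boundary values as $\vartheta$.

Compose $\partial$ with a $\Qb$-rational linear form on $\Lambda^+$, and then with the orthogonal projection $\cS\to M$. By Lemma \ref{lem:span}, the resulting morphism $H^+\to M$ is non-zero for some choice of the linear form. As $M$ is simple and $H^+$ is semisimple, it has a section $\phi$. The last assertion is Proposition \ref{prop:boundary}(iii).
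\end{proof}

\section{Proof of Theorem \ref{thm:main}, III: conclusion}\label{sect:cup}

We write $\alpha_T=c_T^*\alpha_\varnothing$ for the harmonic form $\phi(e_T)$. At the place $i$ it has type $(r,0)$ if $i\notin T$, and type $(0,r)$ otherwise. Fix an index $j$. We shall construct a motivic subspace of $\End(M)$ which contains $u_j^\pm$ and commutes with $h_i$ for all $i\ne j$.

\subsection{A cycle}

Let $v\in W$ be positive at $j$ and negative at every other real place, and let $s$ be the reflection in $v$. It normalises $G$, and acts holomorphically on $\cD$, commuting with the $c_i$. Put
\[ \cD_v=\{(z_i)\in\cD: v\in z_j,\text{ and }v\perp z_i\text{ for }i\ne j\}. \]
This is a totally geodesic submanifold on which $s=c_j$. Its factor at $i\ne j$ is a complex hypersurface, as for the special cycles of \cite{KM}. Its factor at $j$ consists of two copies of real hyperbolic $2r$-space, each totally real in $\cD_j$.

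\begin{lemma}\label{lem:v}
We can choose $v$ so that the restriction of $\alpha_\varnothing$ to $\cD_v$ is non-zero.
\end{lemma}

\begin{proof}
The condition is open, so it suffices to find such a $v$ in $W\otimes_\QQ\RR$. Let $z$ be a point at which $\alpha_\varnothing\ne0$, and take $v_j\in z_j$. Restriction of $(r,0)$-forms to a totally real subspace of maximal dimension is injective. For $i\ne j$, let $v_i$ run over an orthogonal basis of $z_i^\perp$. The tangent spaces of the resulting hypersurfaces are the coordinate hyperplanes, and restriction of $(r,0)$-forms to these is jointly injective, since $r<2r$. A tensor product of injective maps is injective, so some choice works.
\end{proof}

Fix such a $v$, and shrink $\Gamma$ so that it fixes $\alpha_\varnothing$ and is normalised by $s$. Then $s$ is an algebraic involution of $X$. Let $X_v$ be the quotient of $\cD_v$ by $\Gamma\cap\Spin(v^\perp)$. It is a complete orientable manifold of finite volume, on which $s^*\overline E=\overline E$.

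\subsection{A cup product}

Let $\omega_i$ be the Chern form of the tautological line bundle on $\cD_i$. It is a non-zero multiple of the invariant K\"ahler form, and represents an algebraic class on $X$. Put $\omega=\prod_{i\ne j}\omega_i^{r-1}$, and define
\[ \beta:M\otimes\overline M\longrightarrow H^*(X,E\otimes s^*\overline E),\qquad a\otimes\bar b\longmapsto\omega\cup\phi(a)\cup s^*\overline{\phi(b)}. \]
This is a motivic map to the pure part of the cohomology of $\cA\times_Xs^*\cA$. Hence
\[ B_j=\{u\in\End(M):\text{the functional }a\otimes\bar b\mapsto\langle ua,b\rangle\text{ vanishes on }\ker\beta\} \]
is a motivic subspace of $\End(M)$.

\begin{lemma}\label{lem:commute}
If $T$ and $T'$ differ at some $i\ne j$, then $\beta(e_T\otimes\bar e_{T'})=0$. Consequently $B_j$ commutes with $h_i$ for all $i\ne j$.
\end{lemma}

\begin{proof}
At the place $i$, the form $\alpha_T\wedge s^*\overline{\alpha_{T'}}$ has type $(2r,0)$ or $(0,2r)$. So its product with $\omega_i$ is zero.
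\end{proof}

For $T$ not containing $j$, put $\eta_T=\omega\wedge\alpha_T\wedge s^*\overline{\alpha_{T\cup\{j\}}}$. We shall detect these forms by integrating them over $X_v$. As $X_v$ is not compact, we need the following lemma.

\begin{lemma}\label{lem:cusp}
The forms $\eta_T$ are cuspidal and bounded. If a linear combination of them is exact, then it has a bounded primitive.
\end{lemma}

\begin{proof}
The unipotent radical of every proper rational parabolic subgroup contains a $G(F)$-conjugate $U'$ of $U$. So for cuspidality it suffices to show that the average of $\eta_T$ over each $U'$ is zero.

Fix a component of $\cD$. It determines an orientation of the real line $\operatorname{Lie}(U')\otimes_{\sigma_j}\RR$, namely the direction in which imaginary translation preserves the component. The forms $\alpha_T$ and $\overline{\alpha_{T\cup\{j\}}}$ both have type $(r,0)$ at $j$, and both have the following properties for every $U'$.
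\begin{itemize}
\item The characters of $U'$ in the Fourier expansion are non-negative at $j$ for this orientation, by Koecher's principle.
\item The average over $U'$ is killed by contraction with the vector field generating $U'$ at $j$, by Proposition \ref{prop:boundary}(i).
\end{itemize}
The reflection $s$ is holomorphic and permutes the rational isotropic planes, so $s^*\overline{\alpha_{T\cup\{j\}}}$ has the same properties.

The characters are indexed by $F$, and an element of $F$ which vanishes at $j$ is zero. So by the first property, the average of the product of our two forms is the product of their averages. This has type $(2r,0)$ at $j$, and by the second property it is killed by contraction with a non-zero real tangent vector to $\cD_j$. Hence it vanishes.

A product of automorphic forms has uniform moderate growth, and a cuspidal form of uniform moderate growth is rapidly decreasing, together with its derivatives \cite[I.2]{MW}. The Laplacian has discrete spectrum on square-integrable cuspidal forms. So a combination $\eta$ of the $\eta_T$ can be written as $\eta_0+d\xi$, where $\eta_0$ is a harmonic cusp form, and $\xi$ is cuspidal with all its derivatives square-integrable, hence bounded. Harmonic cusp forms inject into cohomology \cite[\S 5]{Bor}, so $\eta_0=0$ if $\eta$ is exact.
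\end{proof}

\begin{proposition}\label{prop:positive}
The subspace $B_j$ contains $u_j^+$ and $u_j^-$.
\end{proposition}

\begin{proof}
The kernel of $\beta$ is stable under $c_j\otimes c_j$, so $B_j$ is stable under conjugation by $c_j$. It therefore suffices to treat $u_j^-$.

The kernel of $\beta$ is the sum of its Hodge components. The functional attached to $u_j^-$ is supported on the component spanned by the $e_T\otimes\bar e_{T'}$ with $n_{T'}-n_T=k_j+1$. By Lemma \ref{lem:commute}, both $\beta$ and the functional kill all of these vectors except those with $T'=T\sqcup\{j\}$. On the latter, the functional is $(-1)^{n_T}$ times a constant. So we must prove that
\begin{equation}\label{eq:goal}
\sum\nolimits_{T\not\ni j}\lambda_T\eta_T\ \text{ exact}\quad\Longrightarrow\quad\sum\nolimits_{T\not\ni j}(-1)^{n_T}\lambda_T=0.
\end{equation}

Since $s=c_j$ on $\cD_v$, the restriction of $\eta_T$ to $X_v$ is $\omega\wedge\alpha_T\wedge\overline{\alpha_T}$. The polarisation gives a flat Hermitian form on each $E_i$, which is definite on the two extreme Hodge pieces, with signs differing by $(-1)^{m_i}$. Contracting with the product of these forms turns $\eta_T|_{X_v}$ into a scalar form $\eta_T'$ of top degree. At each point, $\eta'_T$ is the value on $\alpha_T|_{X_v}$ of a tensor product of $d$ sesquilinear forms, each of which is a multiple of a definite one:
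\begin{itemize}
\item At $i\ne j$ we have $\kappa\mapsto\omega_i^{r-1}\wedge\kappa\wedge\bar\kappa$, on a complex space of dimension $2r-1$. This is a non-zero multiple of the norm, both on $(r,0)$-forms and on $(0,r)$-forms. Including the coefficients, the two constants differ by $(-1)^{r+m_i}=(-1)^{k_i+1}$.
\item At $j$ we have $\kappa\mapsto\kappa\wedge\bar\kappa$, on a real space of dimension $2r$. Restriction is equivariant for $\SO(2r)$, so it takes $\bigwedge_+$ to an eigenspace of the Hodge star. On this eigenspace $\kappa\wedge\bar\kappa$ is a non-zero multiple of $\kappa\wedge*\bar\kappa$. Here we use that $\alpha_\varnothing$ has type $+$.
\end{itemize}
Therefore
\[ \eta'_T=(-1)^{n_T}\,b\cdot\big\|\alpha_T|_{X_v}\big\|^2\,d\mathrm{vol}, \]
where $b$ is a nowhere-vanishing locally constant function, independent of $T$. Each $c_i$ is an isometry of $X_v$ and preserves the Hodge metric. Hence
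\[ \int_{X_v}b^{-1}\eta'_T=(-1)^{n_T}\int_{X_v}\big\|\alpha_\varnothing|_{X_v}\big\|^2\,d\mathrm{vol}. \]
The integral on the right is finite by Lemma \ref{lem:cusp}, and positive by Lemma \ref{lem:v}.

If $\sum\lambda_T\eta_T$ is exact, then $\sum\lambda_Tb^{-1}\eta'_T$ is bounded and has a bounded primitive. Since $X_v$ is complete and has finite volume, its integral vanishes by Gaffney's form of Stokes' theorem \cite{Gaf}. This proves \eqref{eq:goal}.
\end{proof}

\subsection{End of the proof}

Fix $i$, and let $A_i'$ be the centraliser in $\End(M)$ of $\sum_{j\ne i}B_j$. It is motivic, since the $B_j$ are. The elements $u_j^\pm$ generate $A_j$, so Proposition \ref{prop:positive} gives $A_i'\subseteq A_i$. Lemma \ref{lem:commute} gives $h_i\in A_i'$. Thus the trace-zero part of $A_i'$ is a non-zero motivic subspace of $\fa_i$, and by Lemma \ref{lem:simple} it is all of $\fa_i$. Hence $A_i=A_i'$ is motivic, and Theorem \ref{thm:main} is proved. \qed

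\begin{remark}
The following picture is not used in the proof, but explains the choice of $X$. Let $\pi$ be the representation generated by $f$. In Arthur's notation, $\phi(M)$ and its reflection should belong to the two inequivalent parameters of shape $\pi\boxtimes[r+1]$, and their product should meet the parameter $\operatorname{Ad}\pi\boxplus[2r-1]$. For $r=3$ these three parameters are permuted by triality. On $Y\times Y$, the two summands of $\pi\otimes\pi^\vee=\operatorname{Ad}\pi\oplus1$ at a given place lie in the same degree, and both are killed by the partial Lefschetz operator. On $X$ the trivial summand becomes part of a Lefschetz string while $\operatorname{Ad}\pi$ does not, so the class $\omega_i$ can tell them apart.
\end{remark}

\end{document}
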